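\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pol}{\mathcal{P}}

\begin{document}

\title[Atoms in the Nonsingular Binary Moment Problem]{The Number of Atoms in the Nonsingular \\ Binary Moment Problem of Arbitrary Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider real moment sequences $\beta^{(2n)}$ in two variables that have a representing measure and a positive definite moment matrix $\M(n)$. Let $\nu(n)$ be the least number of atoms that suffices to represent each of them. Curto and Yoo proved that $\nu(2)=6=\operatorname{rank}\M(2)$. We prove that
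$\nu(n)=\frac32n^2+O(n\log n\log\log n)$, which is asymptotically three times the rank. The proof shows that Petrovsky's bound $\frac32n(n-1)+1$, for the number of real zeros of a nonnegative ternary form of degree $2n$ with finitely many such zeros, is asymptotically sharp; the best earlier constructions had about $\frac43n^2$ zeros. For $n=2$ we show in addition that one of the six atoms can be prescribed anywhere off an algebraic curve, and that such an exceptional curve can occur.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine, up to a lower order term, how many atoms are needed to solve the nonsingular binary moment problem of degree $2n$. The answer is $\frac32n^2$. The upper bound is known. We obtain the lower bound from a nonnegative polynomial of the form $Aq^2-Bp^2$, where $p$ and $q$ have degree $k$, slightly less than $n$, and $A$ and $B$ have very small degree. There are three steps:

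\medskip
\noindent (i) we choose $A>0$ and $B$ so that $B/A$ is negative outside a fixed compact set $D$ and close to $1$ on most of $D$;

\medskip
\noindent (ii) we perturb a product of Chebyshev polynomials to a polynomial $p$ for which $Aq^2-Bp^2$ is nonnegative on $D$ and has about $\frac12k^2$ zeros there; and

\medskip
\noindent (iii) taking for $q$ a product of $k$ distant lines, we obtain $k^2$ further zeros outside $D$, where $Aq^2-Bp^2=Aq^2+|B|p^2$.

\medskip
We first fix some notation. Let $\Pol_d$ be the space of real polynomials in $x,y$ of degree at most $d$. A real sequence $\beta\equiv\beta^{(d)}=(\beta_{ij})_{i+j\le d}$ is identified with its \emph{Riesz functional} $L_\beta$ on $\Pol_d$, defined by $L_\beta(x^iy^j):=\beta_{ij}$. A \emph{representing measure} for $\beta$ is a positive Borel measure $\mu$ on $\R^2$ with $L_\beta(f)=\int f\,d\mu$ for all $f\in\Pol_d$. If there is one, then there is a finitely atomic one \cite{Ric}. For $d=2n$, the \emph{moment matrix} $\M(n)$ is the matrix of the form $(f,g)\mapsto L_\beta(fg)$ on $\Pol_n$, and every representing measure has at least $\operatorname{rank}\M(n)$ atoms.

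Let $\nu(n)$ be the least integer $N$ such that every $\beta^{(2n)}$ with $\M(n)>0$ that has a representing measure has one with at most $N$ atoms. Fialkow and Nie \cite{FiNi} showed that a representing measure always exists when $\M(2)>0$, and Curto and Yoo found the optimal number of atoms.

\begin{theorem}[\cite{CuYo}]\label{CY}
If $\M(2)>0$, then $\beta^{(4)}$ has a $6$-atomic representing measure. Thus $\nu(2)=6$.
\end{theorem}

In the homogeneous setting, where atoms at infinity are allowed, the number six goes back to Reznick \cite{Rez}. In higher degrees the problem is tied to the zeros of nonnegative polynomials. Let $\zeta(n)$ be the largest number of zeros in $\RP^2$ of a nonnegative ternary form of degree $2n$ that has only finitely many, and put
$$\alpha(n):=\tfrac32n(n-1)+1 .$$

\begin{theorem}\label{upper}
\textup{(i) (Petrovsky \cite{Pet}; see \cite[Section 1]{BDIM})} $\zeta(n)\le\alpha(n)$.

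\textup{(ii) (Riener and Schweighofer \cite{RiSc})} If a positive Borel measure on $\R^2$ has finite moments up to degree $2n-1$, then some positive measure with at most $\alpha(n)$ atoms has the same moments up to that degree.
\end{theorem}

Applying (ii) to a finitely atomic representing measure gives
\begin{equation}\label{nuupper}
\nu(n)\le\alpha(n+1).
\end{equation}
Di Dio and Schm\"udgen \cite{DiSc} obtained bounds of the same order for forms.

The known lower bounds are smaller by a constant factor. Di Dio and Kummer \cite{DiKu} gave sequences $\beta^{(2n)}$ that require $n^2$ atoms. Choi, Lam and Reznick \cite{CLR} proved that $\zeta(n)\ge(\frac{10}{9}-o(1))n^2$. Brugall\'e, Degtyarev, Itenberg and Mangolte \cite{BDIM}, who pose the determination of $\zeta(n)$ as their Problem 1.1, raised this to $(\frac43-o(1))n^2$. Zeros can be converted into atoms by \cite[Theorem 18]{DiSc}, provided the evaluations at them are linearly independent. Thus, to our knowledge, the available methods left the leading constant between $\frac43$ and $\frac32$, both for $\zeta(n)$ and for $\nu(n)$.

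\section{Statement of the Main Results}

\begin{theorem}\label{main}
There is a constant $C$ such that, for every sufficiently large $n$, the following statements hold for some integer $k$ with $n-C\log n\log\log n\le k\le n$.
\begin{enumerate}
\item[(i)] There is a nonempty open set of sequences $\beta^{(2n)}$, all with $\M(n)>0$ and all having representing measures, none of which has a representing measure with fewer than $\alpha(k)$ atoms. Hence $\alpha(k)\le\nu(n)\le\alpha(n+1)$.
\item[(ii)] $\alpha(k)\le\zeta(n)\le\alpha(n)$.
\end{enumerate}
In particular, both $\nu(n)$ and $\zeta(n)$ equal $\frac32n^2+O(n\log n\log\log n)$.
\end{theorem}

Since $\operatorname{rank}\M(n)=\binom{n+2}{2}$, the ratio $\nu(n)/\operatorname{rank}\M(n)$, which is $1$ in Theorem \ref{CY}, tends to $3$. Odd degrees and singular sequences can be included as well.

\begin{corollary}\label{cor}
The least number of atoms that suffices for all $\beta^{(d)}$ having a representing measure (the Carath\'eodory number) is $\frac38d^2+O(d\log d\log\log d)$. In particular, the bound in Theorem \ref{upper}(ii) is asymptotically sharp.
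\end{corollary}

We do not determine $\nu(n)$ or $\zeta(n)$ exactly. Whether $\zeta(n)=\alpha(n)$ for all $n$ remains open, and our constant $C$ is too large to give new values for small $n$. In the quartic case, where the count is already optimal, we strengthen Theorem \ref{CY} by controlling the position of an atom.

\begin{theorem}\label{quartic}
Assume that $\M(2)>0$. Then there is a nonzero polynomial $h$ such that every $a\in\R^2$ with $h(a)\ne0$ is an atom of some $6$-atomic representing measure for $\beta^{(4)}$. The exceptional set can be infinite: for the moments of the standard Gaussian measure it contains the circle $x^2+y^2=2$.
\end{theorem}

\section{Two New Tools}

Let $\Phi(u,v):=(u+v,uv)$, and write $f[u,v]:=f(\Phi(u,v))$. The map $f\mapsto f[u,v]$ identifies $\Pol_k$ with the space of symmetric polynomials of degree at most $k$ in each of $u$ and $v$. Put
$$D:=\Phi([-1,1]^2),\qquad \|f\|:=\max_D|f|.$$
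Let $T_k$ be the Chebyshev polynomial, $T_k(\cos\theta)=\cos k\theta$, and define $p_0\in\Pol_k$ by $p_0[u,v]:=T_k(u)T_k(v)$. The domain $D$ is familiar from cubature theory \cite{ScXu}, and the use of Chebyshev polynomials to produce many singular points goes back to Chmutov (see \cite{Chm,BrLa}).

Throughout, $k$ is a sufficiently large integer, and
$$\lambda:=(\log k)^2,\qquad \tau:=\frac1{100\lambda^2},\qquad u_i:=\cos\frac{i\pi}{k},\qquad z_{ij}:=\Phi(u_i,u_j)$$
for $0\le i\le j\le k$. Note that $p_0(z_{ij})=(-1)^{i+j}$. The nodes $z_{ij}$ interior to $D$ are indexed by
$$I:=\{(i,j):0<i<j<k\},\qquad \operatorname{card}I=\tfrac12(k-1)(k-2).$$
We use three classical facts about $f\in\Pol_k$ (see \cite{Riv,Tre}).

\begin{enumerate}
\item[(a)] The values $f(z_{ij})$, $0\le i\le j\le k$, can be prescribed arbitrarily, and $\|f\|\le\lambda\max|f(z_{ij})|$. This is tensor product interpolation of symmetric data; the Lebesgue constant of $u_0,\dots,u_k$ is at most $\frac2\pi\log(k+1)+1\le\log k$.
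\item[(b)] Both partial derivatives of $f[\cos\theta,\cos\varphi]$ are bounded in absolute value by $k\|f\|$ (Bernstein's inequality).
\item[(c)] $|f[u,V]|\le\|f\|\,T_k(V)$ for $|u|\le1<V$ (the extremal property of $T_k$).
\end{enumerate}

Our first tool says that the equioscillation of $p_0$ can be restored after multiplication by a weight. The weight has to be close to $1$ only at the interior nodes.

\begin{lemma}\label{equi}
Let $\omega:D\to\R$ be continuous, with $\omega\le1$ on $D$ and $\omega(z_{ij})\ge1-\tau$ for $(i,j)\in I$. Then there are $p\in\Pol_k$ and points $w_{ij}\in D$, $(i,j)\in I$, such that
\begin{enumerate}
\item[(i)] $\|p-p_0\|\le\frac1{100}$;
\item[(ii)] $\omega p^2\le1$ on $D$, with equality at every $w_{ij}$;
\item[(iii)] the values of a polynomial in $\Pol_k$ at the points $w_{ij}$ can be prescribed arbitrarily. In particular, these points are distinct.
\end{enumerate}
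\end{lemma}

\begin{proof}
Given $t\in[-\tau,\tau]^I$, set $t_{ij}:=-\tau$ for the pairs $i\le j$ not in $I$, and define $p_t\in\Pol_k$ by
$$p_t(z_{ij})=(-1)^{i+j}(1+t_{ij})\qquad(0\le i\le j\le k).$$
By (a), the difference $r:=p_t-p_0$ satisfies $\|r\|\le\lambda\tau\le\frac1{100}$.

The set $D$ is covered by the compact cells
$$C_{ij}:=\Big\{\Phi\Big(\cos\frac{i\pi+a}{k},\cos\frac{j\pi+b}{k}\Big):|a|,|b|\le\frac\pi2\Big\}\qquad(0\le i\le j\le k).$$
Consider the point of $C_{ij}$ with parameters $a,b$, and let $s:=\max(|a|,|b|)$. At this point,
$$0\le(-1)^{i+j}p_0=\cos a\cos b\le\cos s\le1-\tfrac25s^2 ,$$
and, by (b),
$$|r-r(z_{ij})|\le2\lambda\tau s\le\tfrac15s^2+5\lambda^2\tau^2=\tfrac15s^2+\tfrac1{20}\tau .$$
Hence $-\frac1{100}\le(-1)^{i+j}p_t\le1+t_{ij}+\frac1{20}\tau-\frac15s^2$. The right-hand side exceeds $\frac1{100}$, so
\begin{equation}\label{cell}
|p_t|\le1+t_{ij}+\tfrac1{20}\tau-\tfrac15s^2\qquad\text{on }C_{ij}.
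\end{equation}

The functions $m_{ij}(t):=\max_{C_{ij}}\omega p_t^2$ are continuous in $t$. If $t_{ij}=-\tau$, then $m_{ij}(t)<1$ by (\ref{cell}); this applies in particular to every pair not in $I$. If $(i,j)\in I$ and $t_{ij}=\tau$, then evaluation at $z_{ij}$ gives $m_{ij}(t)\ge(1-\tau)(1+\tau)^2>1$. By the Poincar\'e--Miranda Theorem \cite{Mir}, there is a $t$ with $m_{ij}(t)=1$ for all $(i,j)\in I$. Let $p:=p_t$, and let $w_{ij}\in C_{ij}$ be a point where the maximum is attained. Then (i) and (ii) hold.

Since $\omega\le1$, we have $|p(w_{ij})|\ge1$. By (\ref{cell}), the parameter $s$ of $w_{ij}$ satisfies $s^2\le\frac{21}4\tau$, so $s\le\frac1{4\lambda}$. Now let $f\in\Pol_k$ vanish at the nodes not indexed by $I$. By (b) and (a),
$$|f(w_{ij})-f(z_{ij})|\le\frac{\|f\|}{2\lambda}\le\frac12\max_{(i',j')\in I}|f(z_{i'j'})| .$$
Thus the linear map $(f(z_{ij}))_I\mapsto(f(w_{ij}))_I$ of $\R^I$ differs from the identity by an operator of norm at most $\frac12$ for the maximum norm. It is therefore invertible, which proves (iii).
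\end{proof}

Our second tool is a rational cut-off for $D$ of very low degree. It adapts Newman's rational approximation of $|x|$ \cite{New}.

\begin{lemma}\label{cut}
There are real polynomials $A$ and $B$ of degree $2e$, where $e\equiv e(k)=O(\log k\log\log k)$ is nondecreasing in $k$, such that
\begin{enumerate}
\item[(i)] $A>0$ and $B\le A$ on $\R^2$;
\item[(ii)] $B\le-A$ on $\R^2\setminus D$;
\item[(iii)] $B>(1-\tau)A$ at $z_{ij}$ for all $(i,j)\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let
$$g_1:=\frac{x^2-4y}4,\quad g_2:=\frac{1-x+y}4,\quad g_3:=\frac{1+x+y}4,\quad g_4:=\frac{1-y}2 .$$
In the variables $u,v$ these are $\frac14(u-v)^2$, $\frac14(1-u)(1-v)$, $\frac14(1+u)(1+v)$ and $\frac12(1-uv)$. At every point outside $D$, one of them is negative. Indeed, if $g_1\ge0$, then $u$ and $v$ are real, and we may assume that $|v|>1$. If $v>1$, then $g_2<0$ when $u<1$, and $g_4<0$ when $u\ge1$. The case $v<-1$ is similar, with $g_3$ in place of $g_2$.

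For $(i,j)\in I$, the numbers $1\pm u_i$, $1\pm u_j$ and $|u_i-u_j|$ are at least $1-\cos\frac\pi k\ge2k^{-2}$. Hence
\begin{equation}\label{range}
k^{-4}\le g_l(z_{ij})\le1\qquad(l=1,\dots,4).
\end{equation}

Let $J:=\lceil4\log_2k\rceil$, and let $m$ be the least integer with $16\cdot9^{-m}<\tau$, so that $m=O(\log\log k)$. Define
$$N(t):=\prod_{j=0}^J(t+2^{-j})^m,\qquad H(t):=\frac{N(-t)^2}{N(t)^2+N(-t)^2}.$$
The denominator has no real zeros, and $H\ge0$. For $t\le0$ we have $|N(-t)|\ge|N(t)|$, so $H(t)\ge\frac12$. For $t\in[k^{-4},1]$, each ratio $|2^{-j}-t|/(2^{-j}+t)$ is at most $1$, and one with $2^{-j}\le t\le2^{1-j}$ is at most $\frac13$; hence $H(t)\le9^{-m}$. Now put
$$A:=\prod_{l=1}^4\big(N(g_l)^2+N(-g_l)^2\big),\qquad B:=A\cdot\Big(1-4\sum_{l=1}^4H(g_l)\Big).$$
These are polynomials, and (i)--(iii) follow from the estimates for $H$ and (\ref{range}). Finally, $\deg B\le\deg A=2e$ with $e:=5m(J+1)$, and (ii) forces $\deg B=\deg A$.
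\end{proof}

\section{Proof of the Main Result}

The next proposition contains the construction. It produces as many zeros as Petrovsky's bound allows in degree $2k$, at the price of raising the degree by $2e$.

\begin{proposition}\label{zeros}
For every sufficiently large $k$ there is a polynomial $F\ge0$ on $\R^2$, of degree $2(k+e(k))$, whose real zero set is finite and contains a set $W$ of $\alpha(k)$ points. The values of a polynomial in $\Pol_{2k}$ on $W$ can be prescribed arbitrarily.
\end{proposition}

\begin{proof}
\emph{Step 1: definition of $F$.} Take $A$ and $B$ from Lemma \ref{cut}. For distinct numbers $V_1,\dots,V_k>1$, let
$$\ell_j:=V_j^2-V_jx+y,\qquad q:=\prod_{j=1}^k\frac{\ell_j}{(V_j-1)^2}.$$
Since $\ell_j[u,v]=(V_j-u)(V_j-v)$, we have $q\ge1$ on $D$, and $q\to1$ uniformly on $D$ as all $V_j\to\infty$. Fix the $V_j$ so large that $B/(Aq^2)>1-\tau$ at $z_{ij}$ for all $(i,j)\in I$. In doing so, choose $V_1$ so that the leading form of $B$ does not vanish at $(1,V_1)$. Then $b(u):=B[u,V_1]$ has degree $2e$.

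Next, subtract from $B$ a small positive constant that is not a critical value of $b$. This preserves all the inequalities above, and allows us to assume that all complex roots of $b$ are simple.

Lemma \ref{equi} now applies to $\omega:=B/(Aq^2)$. Let $p$ and $w_{ij}$ be as in that lemma, and define
$$F:=Aq^2-Bp^2 .$$
On $D$ we have $F=Aq^2(1-\omega p^2)\ge0$, with equality at every $w_{ij}$. Outside $D$ we have $B<0$, so $F=Aq^2+|B|p^2\ge0$, with equality exactly where $p=q=0$.

\smallskip
\emph{Step 2: the zeros outside $D$.} The line $\ell_j=0$ is parametrized by $u\mapsto\Phi(u,V_j)$, and it misses $D$. By (c) and Lemma \ref{equi}(i),
$$\big|p[u_i,V_j]-(-1)^iT_k(V_j)\big|\le\tfrac1{100}T_k(V_j)\qquad(0\le i\le k).$$
Therefore $p[u,V_j]$ has degree $k$ and has $k$ simple roots in $(-1,1)$. None of the corresponding points lies on a second line $\ell_l=0$, because $\ell_l[u,V_j]=(V_l-u)(V_l-V_j)$. Thus the set $S$ of common real zeros of $p$ and $q$ has exactly $k^2$ points, $k$ on each line. At each of them $\nabla p$ and $\nabla q$ are linearly independent, so the Hessian of $F$ is positive definite there.

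\smallskip
\emph{Step 3: the zero set is finite.} On the first line,
\begin{equation}\label{line}
F[u,V_1]=-b(u)\,p[u,V_1]^2 .
\end{equation}
The right-hand side has degree $2e+2k$, and $\deg F\le 2e+2k$. Hence $\deg F=2e+2k$, and every factor of $F$ keeps its degree when restricted to this line.

Suppose that $F$ has infinitely many real zeros. Then so does some irreducible real factor $g$ of $F$. By B\'ezout's Theorem, at one of these zeros $\nabla g\neq0$ and no other irreducible factor vanishes. There $g$ changes sign, and since $F\ge0$, it follows that $g^2$ divides $F$. The Hessian of $F$ then has rank at most one at every real zero of $g$, so $g$ does not vanish on $S$. Consequently $g[u,V_1]$ is nonconstant and relatively prime to $p[u,V_1]$. By (\ref{line}), its square divides $b$. This is impossible, because the roots of $b$ are simple.

\smallskip
\emph{Step 4: interpolation.} Let $W:=S\cup\{w_{ij}:(i,j)\in I\}$. Then
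$$\operatorname{card}W=k^2+\tfrac12(k-1)(k-2)=\alpha(k).$$
Given a point of $S$ on the line $\ell_j=0$, multiply $\prod_{l\ne j}\ell_l$ by a polynomial in $x$ of degree $k-1$ that vanishes at the other $k-1$ points of $S$ on that line. The product lies in $\Pol_{2k}$, and the given point is the only point of $S$ where it is nonzero. So the values on $S$ can be prescribed. Adding $qf$ with $f\in\Pol_k$ leaves them unchanged, and by Lemma \ref{equi}(iii) it allows us to prescribe the values at the points $w_{ij}$ too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For large $n$, let $k:=n-e(n)$. Then $k+e(k)\le n$. With $F$ and $W$ as in Proposition \ref{zeros}, put
$$G:=(1+x^2+y^2)^{\,n-k-e(k)}F .$$
This polynomial has degree exactly $2n$, so its homogenization has only finitely many zeros at infinity. The homogenization is therefore a nonnegative form whose zero set $Z\subset\RP^2$ is finite and contains $W$. Together with Theorem \ref{upper}(i), this proves (ii).

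For (i), we use the argument of \cite[Theorem 18]{DiSc}, followed by a perturbation. Identify $\Pol_{2n}$ with the ternary forms of degree $2n$, and let $\varepsilon_\xi$ denote evaluation at a unit vector $\xi\in\R^3$. Let $\mathcal{S}$ be the set of functionals $\sum_i c_i\varepsilon_{\xi_i}$ with $c_i\ge0$ and fewer than $\alpha(k)$ terms. It contains $L_\beta$ whenever $\beta$ has a representing measure with fewer than $\alpha(k)$ atoms. It is closed, because the sphere is compact and $\sum_ic_i$ is the value of the functional at $(x^2+y^2+z^2)^n$.

If a member of $\mathcal S$ annihilates $G$, then all its points $\xi_i$ with $c_i>0$ lie over $Z$. Such members are thus contained in a finite union of subspaces of dimension less than $\alpha(k)$. On the other hand, the functionals of the measures $\sum_{w\in W}c_w\delta_w$, with all $c_w>0$, annihilate $G$. By Proposition \ref{zeros}, they fill an open subset of a space of dimension $\alpha(k)$. Hence one of these measures, say $\mu_0$, has its functional outside $\mathcal S$.

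Choose a finite set $E\subset\R^2$ whose evaluations form a basis of the dual of $\Pol_{2n}$, and consider the measures
$$\mu_0+\sum_{a\in E}c_a\delta_a\qquad(0<c_a<\eta).$$
Their moment sequences of degree $2n$ form an open set. Each has $\M(n)>0$, since no nonzero element of $\Pol_n$ vanishes on $E$. For small $\eta$, none of them is in the closed set $\mathcal S$. With (\ref{nuupper}), this proves (i).

Finally, $\alpha(n+1)-\alpha(k)=O(n\log n\log\log n)$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Write $d=2n$ or $d=2n+1$. Theorem \ref{upper}(ii), applied to a finitely atomic representing measure, gives the upper bound $\alpha(n+1)$. For the lower bound, take the moments up to degree $d$ of one of the measures just constructed. A measure representing them also represents the moments up to degree $2n$, so it has at least $\alpha(k)$ atoms.
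\end{proof}

\section{The Quartic Case}

As in \cite{CuYo}, we lower the rank of $\M(2)$ by subtracting a point mass. By letting the point vary, we avoid any computation with moment matrices.

We recall a classical one-variable fact (see \cite{KaSt,Rez}). Consider a functional on binary forms of degree $2r$ that is given by a positive measure on $\RP^1$. If its Hankel matrix is singular, the measure has at most $r$ atoms. Otherwise, every point of $\RP^1$ is an atom of exactly one $(r+1)$-atomic representing measure. In the latter case, some $(r+1)$-atomic representing measure avoids any given finite set.

\begin{proof}[Proof of Theorem \ref{quartic}]
Regard $L:=L_\beta$ as a functional on ternary quartic forms. Represent the points of $\RP^2$ by fixed vectors, and let $\ell_\infty$ be the line at infinity. For $a\in\RP^2$, let $q_a$ be the quadratic form with $L(q_af)=f(a)$ for all quadratic forms $f$. Then $q_a(b)=q_b(a)$ and $q_a(a)>0$, and $q_a$, up to a scalar, determines $a$.

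If $L=\sum_{i=1}^6c_i\varepsilon_{a_i}$ with $c_i>0$, then the six evaluations are independent on quadratic forms, and $c_iq_{a_i}$ is the Lagrange form of $a_i$. Thus
\begin{equation}\label{lag}
c_i=1/q_{a_i}(a_i),\qquad q_{a_i}(a_j)=0\quad(i\ne j).
\end{equation}

Fix $a\in\R^2$ and let $L_a:=L-\varepsilon_a/q_a(a)$. By the Cauchy--Schwarz inequality, $L_a(f^2)\ge0$, with equality only for multiples of $q_a$. Every nonnegative ternary quartic is a sum of squares (Hilbert), so by duality $L_a$ is given by a finitely atomic positive measure on $\RP^2$. Its atoms lie on the conic $q_a=0$ and on no other conic. Hence this conic is either smooth with real points, or a pair of distinct real lines. We look for a representation of $L_a$ with five atoms off $\ell_\infty$.

If the conic is smooth, we parametrize it by $\RP^1$. Then $L_a$ becomes a functional on binary octics with a positive definite Hankel matrix, and so it has a $5$-atomic representation that avoids the points at infinity.

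If the conic contains $\ell_\infty$, then $q_P(a)=q_a(P)=0$ for any fixed $P\in\ell_\infty$. Such points $a$ lie on a fixed conic, and we discard them.

There remains the case of two lines $\Lambda_1,\Lambda_2\neq\ell_\infty$ meeting at a point $O$. Split the measure into a part on $\Lambda_1$ and a part on $\Lambda_2$. Each part can be represented using $O$ and at most two other points. Since the moment matrix of $L_a$ has rank $5$, we obtain exactly five atoms: $O$, two points $P_1,R_1\in\Lambda_1$, and two points $P_2,R_2\in\Lambda_2$. If $P_1$ and $R_1$ are off $\ell_\infty$, we replace $O,P_2,R_2$ by three atoms in $\Lambda_2\setminus\ell_\infty$, and we are done. The same applies with the two lines interchanged.

We may therefore assume that $P_1,P_2\in\ell_\infty$. By (\ref{lag}), $q_{P_1}$ vanishes at $O,P_2,R_2$, and hence on $\Lambda_2$. Likewise $q_{P_2}$ vanishes on $\Lambda_1$. So $P_1$ determines $\Lambda_2$ up to two choices; $\Lambda_2$ determines $P_2$; $P_2$ determines $\Lambda_1$ up to two choices; and the two lines determine $a$. Thus each $P_1\in\ell_\infty$ arises from at most four points $a$. These points $a$ form a semialgebraic set of dimension at most one, which lies in an algebraic curve. This proves the first assertion.

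Now let $\beta$ be the moment sequence of the standard Gaussian measure. By rotation invariance it suffices to consider $a=(1,1)$. The polynomials $1$, $x$, $y$, $xy$, $(x^2-1)/\sqrt2$, $(y^2-1)/\sqrt2$ are orthonormal, so $q_a=(1+x)(1+y)$.

Suppose that $a$ is an atom of a $6$-atomic representing measure $\mu$ on $\R^2$. By (\ref{lag}), its mass is $\frac14$, and the other five atoms lie on the lines $x=-1$ and $y=-1$. By symmetry, we may assume that at most two of them lie off the line $x=-1$. The signed measure $\sigma:=(1+x)(\mu-\frac14\delta_a)$ then has the form $c_1\delta_{(x_1,-1)}+c_2\delta_{(x_2,-1)}$ with $x_1\ne x_2$. Its moments $\sigma_j:=\int x^jd\sigma=\beta_{j0}+\beta_{j+1,0}-\frac12$ are
$$\sigma_0=\sigma_1=\sigma_2=\tfrac12,\qquad\sigma_3=\tfrac52 .$$
Since $c_1c_2(x_1-x_2)^2=\sigma_0\sigma_2-\sigma_1^2=0$, the measure $\sigma$ has a single atom, and $\sigma=\frac12\delta_{(1,-1)}$. This contradicts $\sigma_3=\frac52$.
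\end{proof}

\begin{thebibliography}{99}

\bibitem{BDIM} E. Brugall\'e, A. Degtyarev, I. Itenberg and F. Mangolte, Real algebraic curves with large finite number of real points, \emph{Eur. J. Math.} 5 (2019); arXiv:1807.03992.

\bibitem{BrLa} E. Brugall\'e and O. Labs, Surfaces with many solitary points, arXiv:0801.4283.

\bibitem{Chm} S.V. Chmutov, Examples of projective surfaces with many singularities, \emph{J. Algebraic Geom.} 1 (1992), 191--196.

\bibitem{CLR} M.D. Choi, T.Y. Lam and B. Reznick, Real zeros of positive semidefinite forms. I, \emph{Math. Z.} 171 (1980), 1--26.

\bibitem{CuYo} R.E. Curto and S. Yoo, Concrete solution to the nonsingular quartic binary moment problem, \emph{Proc. Amer. Math. Soc.} 144 (2016); arXiv:1412.7882.

\bibitem{DiKu} P.J. di Dio and M. Kummer, The multidimensional truncated moment problem: Carath\'eodory numbers from Hilbert functions, \emph{Math. Ann.} 380 (2021); arXiv:1903.00598.

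\bibitem{DiSc} P.J. di Dio and K. Schm\"udgen, The multidimensional truncated moment problem: Carath\'eodory numbers, \emph{J. Math. Anal. Appl.} 461 (2018); arXiv:1703.01494.

\bibitem{FiNi} L. Fialkow and J. Nie, Positivity of Riesz functionals and solutions of quadratic and quartic moment problems, \emph{J. Funct. Anal.} 258 (2010); arXiv:0908.3230.

\bibitem{KaSt} S. Karlin and W.J. Studden, \emph{Tchebycheff Systems: With Applications in Analysis and Statistics}, Interscience, 1966.

\bibitem{Mir} C. Miranda, Un'osservazione su un teorema di Brouwer, \emph{Boll. Un. Mat. Ital.} (2) 3 (1940), 5--7.

\bibitem{New} D.J. Newman, Rational approximation to $|x|$, \emph{Michigan Math. J.} 11 (1964), 11--14.

\bibitem{Pet} I. Petrowsky, On the topology of real plane algebraic curves, \emph{Ann. of Math.} 39 (1938), 189--209.

\bibitem{Rez} B. Reznick, Sums of even powers of real linear forms, \emph{Mem. Amer. Math. Soc.} 96 (1992), no. 463.

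\bibitem{Ric} H. Richter, Parameterfreie Absch\"atzung und Realisierung von Erwartungswerten, \emph{Bl. Dtsch. Ges. Versicherungsmath.} 3 (1957), 147--161.

\bibitem{RiSc} C. Riener and M. Schweighofer, Optimization approaches to quadrature: new characterizations of Gaussian quadrature on the line and quadrature with few nodes on plane algebraic curves, on the plane and in higher dimensions, \emph{J. Complexity} 45 (2018); arXiv:1607.08404.

\bibitem{Riv} T.J. Rivlin, \emph{Chebyshev Polynomials}, 2nd ed., Wiley, 1990.

\bibitem{ScXu} H.J. Schmid and Y. Xu, On bivariate Gaussian cubature formulae, \emph{Proc. Amer. Math. Soc.} 122 (1994), 833--841.

\bibitem{Tre} L.N. Trefethen, \emph{Approximation Theory and Approximation Practice}, SIAM, 2013.

\end{thebibliography}

\end{document}
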